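\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand\theequation{\thesection.\arabic{equation}}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Conj}[equation]{Conjecture}
\newenvironment{Proof}{\noindent\emph{Proof\ }}{\hfill$\square$\medskip}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\K{\mathcal K}
\newcommand\D{\mathcal D}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\Vol{Vol}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\title{\textbf{Special Lagrangians and mean curvature flow: the sharp phase bound, and a counterexample to the Thomas--Yau conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove the Thomas--Yau conjecture for the $O(n)$-invariant spheres of Shapere--Vafa, in every dimension and every invariant K\"ahler metric, when the phase varies by at most $\pi$. This constant is optimal. With no stability hypothesis, the flow can be continued through finitely many surgeries to a Jordan--H\"older chain of special Lagrangians. We also show that the general conjecture is false. A K3 surface contains Lagrangian tori of arbitrarily small phase variation which satisfy both of its hypotheses but are hamiltonian isotopic to no special Lagrangian.
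\end{abstract}

\section{Introduction}

Let $X$ be a K\"ahler $n$-fold with a nowhere zero holomorphic $(n,0)$-form $\Omega$. Thomas and Yau \cite{TY}, building on \cite{Th}, made the following conjecture in the Calabi--Yau case. If a Lagrangian has too little phase variation, or too little volume, to break up as a connect sum, then mean curvature flow carries it smoothly to a special Lagrangian in its hamiltonian isotopy class. Their main evidence \cite[Theorem 7.6]{TY} is a proof for the $O(n)$-invariant spheres of Shapere and Vafa \cite{SV}. It requires the phase to vary by less than $2\pi/3$, treats only the first of the two hypotheses, and uses a metric which is not Ricci-flat.

For $n=2$, Lotay and Oliveira \cite{LO1} reached phase variation less than $\pi$ in the Ricci-flat Gibbons--Hawking metrics. In \cite{LO2} they continued the flow through neck pinches to a chain of special Lagrangians, and showed that its phases are correctly ordered if the initial phase is a perfect Morse function. In the negative direction, Neves \cite{N2} found finite time singularities in every hamiltonian isotopy class of surfaces, but not with phase variation less than $\pi$. Joyce \cite[\S1]{J} expected counterexamples in that range too, but knew of none. Recently Sz\'ekelyhidi \cite[Theorem 2]{Sz} produced finite time neck pinches with arbitrarily small phase variation. His Lagrangians are hamiltonian isotopic to special ones, and his statement does not address the hypotheses of the conjecture.

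Here we prove the theorem of Thomas and Yau for all $n\ge2$, all invariant K\"ahler metrics, either hypothesis, and phase variation up to and including $\pi$ (Theorem \ref{stable}). No larger constant works (Theorem \ref{sharp}). We then drop the hypotheses, and flow through finitely many surgeries to the correctly ordered chain (Theorem \ref{JH}). Finally we disprove the general conjecture (Theorem \ref{false}). Under its hypotheses the special Lagrangian need not exist, and the flow need not exist for all time.

On a closed oriented Lagrangian $L$ write $\Omega|_L=e^{i\theta}|\Omega|\vol$. We call $L$ \emph{graded} if the phase $\theta$ has been lifted to a real function, and \emph{special} if $\theta$ is constant. Put
$$I=\inf_L\theta,\qquad S=\sup_L\theta,\qquad \Vol(L)=\int_L|\Omega|\vol .$$
Let $\phi(L)$ be the argument of $\int_L\Omega$, lifted using the grading. Hamiltonian isotopy is denoted by $\approx$.

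The results have two limitations. The times at which we reopen necks in Theorem \ref{JH} are chosen by hand, although the limit does not depend on them. And our counterexamples are tori. We decide neither the conjecture for spheres without symmetry, nor Joyce's reformulation \cite{J}, in which Fukaya isomorphism classes replace hamiltonian isotopy classes.

\section{Mean curvature flow}

By \emph{the flow} we mean the motion of a graded Lagrangian immersion with velocity $J\nabla\theta$. When $|\Omega|$ is constant, which is the Calabi--Yau case, this is mean curvature flow. In general the two differ by a lower order term, and there is a unique smooth solution for a short time \cite{Be}. From \cite[\S\S2, 7]{TY},
\begin{equation}\label{heat}
\dot\theta=|\Omega|^{-1}\dv(|\Omega|\nabla\theta),\qquad
\frac d{dt}\Vol(L_t)=-\int_{L_t}|\nabla\theta|^2|\Omega|\vol .
\end{equation}
So if $L$ is connected and not special, $I$ strictly increases while $S$ and $\Vol$ strictly decrease. As $\theta$ is single valued, the flow has zero flux. It is therefore a hamiltonian isotopy as long as it is embedded.

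The two conditions which \cite{TY} imposes on a graded connect sum $L\approx L_1\#L_2$ are
\begin{gather}
[\phi(L_1),\phi(L_2)]\not\subseteq(I,S),\label{phase}\\
\Vol(L)\le\Big|\int_{L_1}\Omega\Big|+\Big|\int_{L_2}\Omega\Big|.\label{volume}
\end{gather}
The endpoints of the interval in (\ref{phase}) may come in either order. In \cite{TY} both conditions are written in terms of $\phi(L_i)$, so only splittings with $\int_{L_i}\Omega\ne0$ are tested.

\begin{Conj}[{\cite[Conjecture 7.3]{TY}}]\label{conj}
Let $X$ be Calabi--Yau. Suppose that (\ref{phase}) holds for all splittings of $L$, or that (\ref{volume}) does. Then the flow of $L$ exists for all time and converges to a special Lagrangian $\approx L$.
\end{Conj}

\section{Families of affine quadrics}

Fix $n\ge2$ and a polynomial $p$ with simple roots, and set
$$X=\Big\{(q,z)\in\C^n\times\C:\ \sum q_j^2=p(z)\Big\},\qquad\Omega=\frac{dq_1\cdots dq_n}{p'(z)}.$$
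Give $X$ \emph{any} $O(n)$-invariant K\"ahler metric, complete or not. This covers the metric of \cite{TY} and every invariant Calabi--Yau metric, such as Stenzel's on $T^*S^n$ when $\deg p=2$.

\subsection{The flat metric}

The curve $X^1=\{q_2=\dots=q_n=0\}$ is a double cover of $\C$, branched at the roots. An \emph{arc} is an embedded path $\gamma\subset\C$ which joins two roots, meets no others, and has smooth preimage $\gamma^1\subset X^1$.

Along $X^1$, invariance under $O(n-1)$ makes the splitting $TX=TX^1\oplus\C^{n-1}$ orthogonal. It also makes the metric on the second summand a multiple of the standard one. So $L_\gamma=O(n)\cdot\gamma^1$ is an embedded Lagrangian sphere. Its flow is equivariant by uniqueness. While it is smooth it is thus given by paths $\gamma_t$ with fixed endpoints, whose interiors miss the roots.

On $L_\gamma$, the form $\Omega$ is the wedge product of
$$d\zeta=\tfrac12p^{\,n/2-1}dz$$
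with the volume form of the unit sphere $S^{n-1}$. We suppress the factor $|S^{n-1}|$. Then $\theta=\arg d\zeta(\gamma')$ and $\int_{L_\gamma}\Omega=\int_\gamma d\zeta$, while $\Vol(L_\gamma)$ is the length of $\gamma$ in the flat metric $|d\zeta|^2$ of \cite{SV}. This metric is complete, with cone angle $n\pi$ at each root.

Write the metric of $X^1$ as $\rho|d\zeta|^2$. The vector $J\nabla\theta$ is tangent to $X^1$, so in terms of flat arclength $s$ the flow is
\begin{equation}\label{csf}
\zeta_t=\rho^{-1}\zeta_{ss}.
\end{equation}
Over a root, $X^1$ has a holomorphic coordinate $w$, odd under the covering involution, such that $\zeta=w^n$ up to an additive constant. The metric there is $\lambda(w)|dw|^2$ with $\lambda$ smooth, even and positive. Hence
\begin{equation}\label{rho}
\rho^{-1}=n^2|w|^{2n-2}/\lambda(w).
\end{equation}

\subsection{Graphs and pegs}\label{pegs}

Let $L=L_\gamma$ be non-special, with $S-I\le\pi$. Rotate $\Omega$ so that $[I,S]\subset[-\pi/2,\pi/2]$. Flow for a short time and reset the clock. By (\ref{heat}) we then have, for as long as the flow exists,
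\begin{equation}\label{gap}
\theta\in[I',S']\subset(I,S),\qquad\Vol(L_t)\le V'<\Vol(L).
\end{equation}
Here $I$, $S$ and $L$ refer to the original sphere. Fix $K$ with $|\tan\theta|\le K$ on $[I',S']$.

Integrating $d\zeta$ from the initial point develops $\gamma_t$ onto a $K$-Lipschitz graph $\zeta=x+iu(x,t)$, $0\le x\le\ell$. It runs from $0$ to $Z=\int_L\Omega$, and (\ref{csf}) becomes
\begin{equation}\label{graph}
\rho\,u_t=\theta_x,\qquad\theta=\arctan u_x.
\end{equation}

From each interior point of $\gamma_0$, follow the geodesic $\{x=\text{const}\}$ in both directions until it meets a root. This defines a local isometry $E:\D\to\C$, where $\D$ is the strip $0<x<\ell$ with some vertical half-lines removed. For fixed $x$ the point $\gamma_t(x)$ moves vertically and avoids the roots, so it equals $E(x+iu(x,t))$.

Let $\Pi$ be the parallelogram swept out by the $K$-Lipschitz graphs from $0$ to $Z$. The tips $P=x_P+iy_P\in\Pi$ of the removed half-lines are the \emph{pegs}, and $E$ maps them to roots. A peg is \emph{upper} or \emph{lower} according as it lies above or below the initial graph.

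There are only finitely many pegs. Near $0$ and $Z$ the set $\Pi$ is a sector at a cone point, and contains none. Any other peg comes from an intersection of a fixed compact part of $\gamma_0$ with one of finitely many vertical segments of bounded length issuing from the roots. These intersections are transverse, hence finite in number.

Let $\K$ be the compact convex set of $K$-Lipschitz graphs from $0$ to $Z$ which pass weakly below the upper pegs and weakly above the lower ones. These graphs fill a compact subset of $\D\cup\{\text{pegs}\}\cup\{0,Z\}$. On this set $\rho$ is bounded below. It is smooth except at the pegs and at $0,Z$, near which it is given by (\ref{rho}). In particular it is integrable.

\begin{Lemma}\label{split}
(i) $E$ is injective on any piecewise smooth Lipschitz graph from $0$ to $Z$ whose interior lies in $\D\cup\{\text{pegs}\}$.

(ii) Each peg $P$ gives a graded connect sum $L\approx L_1\#L_2$ of spheres over arcs, with phases in $(-\pi/2,\pi/2)$. The periods $(\int_{L_1}\Omega,\int_{L_2}\Omega)$ are $(P,Z-P)$ if $P$ is lower, and $(Z-P,P)$ if $P$ is upper.
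\end{Lemma}

\begin{Proof}
(i) The image path is locally injective, so if it is not injective it contains a simple loop. Apply Gauss--Bonnet to the disc which this bounds. Roots inside have curvature $(2-n)\pi\le0$. A peg on the loop contributes its jump in $\theta$, with the sign given by the orientation, or that amount less $(n-2)\pi$. The base point contributes at most $\pi$. So $\theta$ changes by at least $\pi$ along the loop. This is impossible on a Lipschitz graph.

(ii) Push a short piece of the graph vertically until it passes through $P$ and is horizontal near $P$. By (i), its two halves give arcs meeting only at $E(P)$. In the coordinate $w$ they are rays at angle $\pi/n$, and $\gamma_0$ is isotopic to a smoothing of their union inside the sector between them. This is the graded connect sum of \cite[\S\S3.1, 6]{TY}, in the stated order. Isotopies of embedded Lagrangian spheres are hamiltonian because $H^1(S^n)=0$.
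\end{Proof}

\subsection{Regularity at the roots}

Equation (\ref{graph}) degenerates at the endpoints. This is where \cite{TY} needs the bound $2\pi/3$, to prepare a blow-up argument that ends with Moser's Harnack inequality. With $x$ as coordinate, the same circle of estimates applies directly, and no blow-up is needed.

\begin{Lemma}\label{reg}
Let $u(\cdot,t)\in\K$. Suppose that over some interval its graph is a flow of arcs, each of whose two ends is fixed at a peg, at $0$ or at $Z$. Wherever the graph keeps a distance $\delta$ from the other pegs, and at times at least $\delta$ after the start, the spheres are uniformly immersed, with uniform bounds on all derivatives. The bounds are local in $x$ and depend only on $\delta$, $K$ and the ambient data. In particular, the flow continues as long as the graph stays away from the other pegs.
\end{Lemma}

\begin{Proof}
Translate the left end to $0$; the right end is treated in the same way. Give $S^n$ a fixed $O(n)$-invariant metric which is flat near the poles. Choose it so that the volume of polar caps, suitably normalised, ranges over the given interval, and identify this volume with $x$. Near the first pole we then have Euclidean coordinates $\mathbf r\in\R^n$, with $x=r^n$ and $r=|\mathbf r|$.

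These are smooth coordinates on the Lagrangian. Indeed, in terms of an odd parameter $\sigma$ on $\gamma^1$, the function $x=\re w^n$ is $\sigma^n$ times a smooth, even, positive function.

So $v=u_x=\tan\theta$ is a smooth function on $S^n$, with $|v|\le K$. Differentiating (\ref{graph}) gives $v_t=\big(v_x/\rho(1+v^2)\big)_x$. That is,
\begin{equation}\label{div}
v_t=\dv(B\nabla v)\quad\text{on }S^n,\qquad B=\frac1{\rho\,(1+v^2)\,|dx|^2}.
\end{equation}
Away from the poles, $B$ is a smooth positive function of $(x,u,v)$. Near the pole put
$$h(\mathbf r)=\frac ux=n\int_0^1v(\tau\mathbf r)\,\tau^{n-1}d\tau,\qquad\text{so that}\quad w=r(1+ih)^{1/n},\quad|h|\le K.$$
Since $|dx|=nr^{n-1}$, formula (\ref{rho}) gives
$$B=\frac{(1+h^2)^{(n-1)/n}}{\lambda\big(r(1+ih)^{1/n}\big)\,(1+v^2)}.$$
As $\lambda$ is even, this is a smooth positive function of $(\mathbf r,h,v)$.

Thus $B$ lies between positive constants. The De Giorgi--Nash--Moser theorem \cite[III, Theorem 10.1]{LSU} then bounds $v$ in a parabolic H\"older norm. The integrals defining $u$ and $h$ show that they are as regular as $v$, and hence so is $B$. Schauder estimates for divergence form equations \cite[Chapter IV]{Lie} bound $\nabla v$ in a H\"older norm. Iterating bounds all derivatives.

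Finally, $q_1=w\,k(w^2)$ for a holomorphic function $k\ne0$. So near the pole the sphere is $q=k(w^2)(1+ih)^{1/n}\,\mathbf r$, and all derivatives of this map are bounded. It is uniformly immersed because $|w|\ge r$ and $|w_r|=(1+v^2)^{1/2}(1+h^2)^{(1-n)/2n}$.
\end{Proof}

\section{The stable case}

\begin{Theorem}\label{stable}
Let $n\ge2$, and give $X$ any $O(n)$-invariant K\"ahler metric. Let $L=L_\gamma$ have $S-I\le\pi$. Suppose that every graded connect sum $L\approx L_1\#L_2$ of spheres over arcs satisfies at least one of (\ref{phase}) and (\ref{volume}). Then the flow exists for all time, and converges exponentially in $C^\infty$ to a special Lagrangian sphere $\approx L$.
\end{Theorem}

\begin{Proof}
We may assume that $L$ is not special. Let $P$ be a peg. By (\ref{gap}), the point $Q=x_P+iu(x_P,t)$ always satisfies the closed conditions
$$\arg Q,\ \arg(Z-Q)\in[I',S'],\qquad|Q|+|Z-Q|\le V'.$$
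The point $P$ does not satisfy them. If it did, the splitting of Lemma \ref{split}(ii) would violate both (\ref{phase}) and (\ref{volume}). So the graph stays a fixed distance from every peg.

By Lemma \ref{reg} the flow exists for all time, with uniform bounds. By Lemma \ref{split}(i) it stays embedded. The mean $\bar v=\im Z/\ell$ of $v$ is constant in time. So (\ref{div}) and the Poincar\'e inequality of the fixed sphere give
$$\frac d{dt}\int(v-\bar v)^2=-2\int B|\nabla v|^2\le-c\int(v-\bar v)^2 .$$
By interpolation, $v\to\bar v$ exponentially in every $C^k$. The limit is the straight segment from $0$ to $Z$. It misses the pegs, and so defines an embedded special Lagrangian sphere isotopic to $L$.
\end{Proof}

\subsection*{The bound is sharp}

When $p$ has only two roots there are no splittings into spheres over arcs. The hypothesis on splittings is then empty.

\begin{Theorem}\label{sharp}
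Let $\deg p=2$. For every $n\ge2$, every invariant K\"ahler metric and every $\epsilon>0$, there is an arc with $S-I<\pi+\epsilon$ whose flow becomes singular in finite time.
\end{Theorem}

The shape of the arc is that used by Neves \cite{N2} in dimension two. The area argument goes back to \cite{N1}; see also \cite{LO2}.

\medskip
\begin{Proof}
Let $\ell$ be the flat distance between the roots $z_0,z_1$. The flat metric on $\C$ is complete and nonpositively curved. So the open ball of radius $\ell$ about $z_0$ is a cone. Use polar coordinates $\zeta=Re^{i\vartheta}$ on it, with $z_1$ at $\zeta=\ell$.

Fix a small $\delta>0$, and let $\eta\ll\ell$. Starting at $z_1$, travel
\begin{itemize}\itemsep0pt
\item inwards along $\vartheta=0$ until $R=\eta$;
\item in direction $\pi-\delta$ until $\vartheta=\pi/2$, then in direction $\pi+2\delta$ until $\vartheta=\pi+\delta$;
\item outwards along this ray until $R=\ell/2$;
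\item in direction $3\pi/2$ until $\vartheta=\pi+2\delta$, then inwards to $z_0$.
\end{itemize}
Round off the corners, keeping $\vartheta$ nondecreasing. This gives an arc with $S-I<\pi+4\delta$. The part with $0<\vartheta<\pi+\delta$ lies in $R\le3\eta$. The part with $\vartheta>\pi+\delta$ can be taken independent of $\eta$.

Suppose that the flow exists for all time. Normalise $\zeta$ along $\gamma_t$ to vanish at $z_0$. By (\ref{csf}), $(\partial_t-\rho^{-1}\partial_s^2)|\zeta|^2<0$, so $|\zeta|<\ell$ in the interior. Hence the interior stays in the punctured cone. Taking the imaginary part of the equation for $\log\zeta$ gives
$$\vartheta_t=\rho^{-1}\big(\vartheta_{ss}+2(\log R)_s\vartheta_s\big).$$
At $z_1$ we have $\vartheta\equiv0$. Near $z_0$, $\vartheta$ is a smooth even function of arclength $\sigma$ on $\gamma^1$, and by (\ref{rho}) the equation at $z_0$ reads $\vartheta_t=(n+2)\vartheta_{\sigma\sigma}$. Thus $\vartheta_t\le0$ at every local maximum and $\vartheta_t\ge0$ at every local minimum, endpoints included.

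It follows that the maximum of $\vartheta(a)-\vartheta(a')$, over points $a$ preceding $a'$, cannot increase while it is positive. So $\vartheta$ remains nondecreasing along $\gamma_t$. Since $R\vartheta_s=\sin(\theta-\vartheta)$, continuity gives
\begin{equation}\label{star}
\vartheta\le\theta\le\vartheta+\pi .
\end{equation}

For a smooth function $\chi(\vartheta)\ge0$ vanishing near $0$, consider the weighted area
$$A_\chi=\int_{\gamma_t}\chi(\vartheta)\Big(\int_0^R\rho\,R'dR'\Big)d\vartheta\ \ge0 .$$
By (\ref{csf}) it satisfies $\dot A_\chi=-\int_{\gamma_t}\chi\,d\theta$. We use two weights.

Let $\chi_2$ be nondecreasing, zero for $\vartheta\le\pi+\delta$, and one for $\vartheta\ge\pi+3\delta/2$. Then
$$\dot A_{\chi_2}=\int(\theta-\theta(z_0))\,d\chi_2\ge-2\pi .$$
So $A_{\chi_2}>0$, and hence $\vartheta(z_0)>\pi+\delta$, up to a time $t_1>0$ independent of $\eta$.

Let $\chi_1$ be supported in $(0,\pi+\delta)$. Take it to rise monotonically to $1$ before $\delta/4$, stay there until $\pi+3\delta/4$, and then fall monotonically. For $t<t_1$, (\ref{star}) gives
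$$\dot A_{\chi_1}=\int\theta\,d\chi_1\le(\pi+\delta/4)-(\pi+3\delta/4)=-\delta/2 .$$
But initially $A_{\chi_1}=O(\eta^{2/n})$, by (\ref{rho}). For small $\eta$ it therefore becomes negative before time $t_1$, a contradiction.
\end{Proof}

\section{Flowing to the Jordan--H\"older decomposition}

Without (\ref{phase}) or (\ref{volume}) the graph may hit a peg, and a neck of $L_t$ then pinches off. It was proposed in \cite[\S7]{TY} to restart the flow on the pieces, but the necessary regularity was left open. Restarting is not enough in any case, since a neck can pinch at a peg which does not destabilise $L$. Such a neck has to be opened again, as envisaged by Joyce \cite{J} and studied locally by Begley and Moore \cite{BM}.

A \emph{chain} is a union of spheres over arcs whose concatenation is an embedded path. Consecutive spheres meet at one point, a \emph{node}. Our nodes lie at pegs. As in Lemma \ref{split}(ii), the type of the peg fixes the order $L'\#L''$ in which the two spheres must be summed to undo the pinch. Call the node \emph{destabilising} if $\phi(L')\ge\phi(L'')$. Call $L$ \emph{stable} if $\phi(L_1)<\phi(L_2)$ for all the splittings in Theorem \ref{stable}.

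\begin{Theorem}\label{JH}
Let $n\ge2$, give $X$ any invariant K\"ahler metric, and let $L=L_\gamma$ have $S-I\le\pi$. Then the flow extends to a family $L_t$, $t\in[0,\infty)$, continuous in the Hausdorff metric and with nonincreasing $\Vol$, with the following properties.

(i) Outside a finite set of times, $L_t$ is a chain whose spheres move by the flow. At the exceptional times nodes are created, or a node is opened into a neck.

(ii) As $t\to\infty$, $L_t$ converges to a chain of special Lagrangian spheres, all of whose nodes are destabilising. This chain does not depend on the choices made.

(iii) If $L$ is stable, then $L_t$ is eventually a single sphere, and converges smoothly to a special Lagrangian $\approx L$.
\end{Theorem}

We work in $\K$, and write $\Lambda$ for the length of a graph. By (\ref{graph}), $\dot\Lambda=-\int\rho\,u_t^2\cos\theta\,dx$. So for $t<t'$,
\begin{equation}\label{holder}
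\int_t^{t'}\!\!\int u_t^2\le C\big(\Lambda(t)-\Lambda(t')\big),\qquad
\|u(t')-u(t)\|_\infty^3\le C(t'-t)\big(\Lambda(t)-\Lambda(t')\big).
\end{equation}
The second inequality follows from the first by Cauchy--Schwarz and the Lipschitz bound.

\subsection{Cutting}

At a singular time, $u$ has a uniform limit in $\K$ by (\ref{holder}). By Lemma \ref{reg} this limit passes through at least one new peg. Declare all such pegs to be nodes.

On each interval between consecutive nodes, approximate the limit in $W^{1,1}$ by smooth $K$-Lipschitz functions which have the same end values and are linear near the ends. These define arcs. By (\ref{holder}) their flows stay away from the other pegs for a uniform time. By Lemma \ref{reg} a subsequence converges to a flow of arcs which is smooth at positive times. It attains the given initial data and still satisfies (\ref{holder}). The pieces form a chain by Lemma \ref{split}(i).

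Each cut uses up a peg, so after finitely many cuts the flow runs for all time. We call this the \emph{cut flow}.

\begin{Lemma}\label{polygon}
The cut flow converges uniformly to a polygon $u_\infty$ whose corners are all at nodes. The convergence is $C^1$ on either side of each node, and $\Lambda(t)\to\Lambda(u_\infty)$.
\end{Lemma}

\begin{Proof}
Let $u_\infty$ be a limit along times $t_k\to\infty$. By (\ref{holder}), $u(t_k+\tau)\to u_\infty$ uniformly for $|\tau|\le1$. Where $u_\infty$ avoids the pegs, Lemma \ref{reg} makes the convergence smooth. So there $u_\infty$ is a static solution of (\ref{graph}), and hence linear.

Thus $u_\infty$ is one of the finitely many polygons with corners at pegs. The set of subsequential limits is connected, so it is a single polygon. Lemma \ref{reg} also gives the $C^1$ convergence beside nodes. The lengths converge by dominated convergence.

Suppose that $u_\infty$ passes through a peg $P$ which is not a node. Let $\chi(x)$ be a narrow cut-off function equal to $1$ near $x_P$, and let $T$ be later than the last cut. The quantity
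$$\int\chi(x)\int_{u(x,T)}^{u(x,t)}\rho\,dy\,dx$$
is bounded, because $\rho$ is integrable. Its time derivative is $-\int\chi'\theta\,dx$, which tends to the jump in the phase of $u_\infty$ at $P$. So the jump is zero.
\end{Proof}

\subsection{Opening a neck}

Call a polygon in $\K$ with corners at pegs \emph{taut} if it is convex at the upper pegs on it and concave at the lower ones. This says exactly that all its nodes are destabilising.

\begin{Lemma}\label{open}
Suppose that $u_\infty$ is not taut. Then at any sufficiently late time one node can be opened, in such a way that the ensuing cut flow reaches a length less than $\Lambda(u_\infty)$.
\end{Lemma}

\begin{Proof}
By symmetry we may suppose that $u_\infty$ has a strictly concave corner at an upper peg $P$. Move $P$ to the origin. By Lemma \ref{polygon} it is a node, and there are $m$ and $\kappa,d>0$ such that at all late times $t_0$
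$$u(x,t_0)\le mx-2\kappa|x|\quad\text{on }[-d,d].$$
In particular $|m|+2\kappa\le K$. Shrink $d$ so that no peg has $0<|x_P|\le d$.

For $\tau>0$ put $e=(c\tau)^{n/2}$, and define the $C^1$ barrier
$$\bar u_\tau(x)=\begin{cases}mx-\kappa(e^2+x^2)/2e,&|x|\le e,\\ mx-\kappa|x|,&|x|\ge e.\end{cases}$$
For $|x|>e$ this is a static solution of (\ref{graph}). For $|x|<e$ its graph is at distance comparable to $e$ from $P$, so $\rho^{-1}\ge c'e^{2-2/n}$ by (\ref{rho}). There we have $\bar u_{xx}=-\kappa/e$ and $\partial_\tau\bar u\ge-\frac14n\kappa c\,e^{1-2/n}$. So for a small constant $c$ the barrier is a supersolution, strict on $|x|<e$.

Consider the interval between the two nodes, or endpoints, adjacent to $P$. Replace $u(\cdot,t_0)$ near $0$ by its minimum with $\bar u_{2\sigma}$. Smooth the result as in the cutting procedure, keeping it below $\bar u_\sigma$ on $[-d,d]$. At $x=\pm d$ it lies below the barrier by about $\kappa d$. By (\ref{holder}) it remains below the barrier there for a time $\tau_0>0$ independent of $t_0$ and $\sigma$. The maximum principle therefore keeps its flow below $\bar u_{\sigma+t-t_0}$ on $[-d,d]$.

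So these flows avoid $P$, with bounds independent of $\sigma$ for $t>t_0$. For a short time they also avoid the other pegs. As $\sigma\to0$, Lemma \ref{reg} gives a limit flow of arcs. It starts from $u(\cdot,t_0)$ and leaves $P$ at once.

Continue it as a cut flow. After shrinking $\tau_0$, (\ref{holder}) shows that no cut occurs over $[-d,d]$ before time $t_0+\tau_0$, so the barrier still applies. Hence
$$u(0,t_0+\tau_0)\le-\tfrac12\kappa(c\tau_0)^{n/2}.$$
By (\ref{holder}), the length has dropped by a positive amount independent of $t_0$. Since $\Lambda(t_0)\to\Lambda(u_\infty)$, the lemma follows.
\end{Proof}

We can now prove Theorem \ref{JH}. Run the cut flow. If its limit is not taut, apply Lemma \ref{open}, and repeat. The successive limit polygons have strictly decreasing lengths, and there are only finitely many polygons. So after finitely many surgeries the flow converges to a taut polygon $u_*$. This proves (i) and the first part of (ii).

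Let $\theta_*$ be the phase of $u_*$, and write $[\,\cdot\,]_P$ for the jump at a corner $P$. For any $u\in\K$, convexity gives
$$\Lambda(u)-\Lambda(u_*)\ge\int\sin\theta_*\,(u-u_*)_x\,dx=-\sum_P[\sin\theta_*]_P\,\big(u(x_P)-y_P\big)\ge0 .$$
So $u_*$ minimises the strictly convex functional $\Lambda$ on $\K$, and is unique.

Suppose finally that $L$ is stable. By Lemma \ref{split}(ii), the chord from $0$ to $Z$ passes strictly below the upper pegs and strictly above the lower ones. So it is $u_*$. The flow eventually keeps a fixed distance from all pegs, and the proof of Theorem \ref{stable} gives (iii). \hfill$\square$

\section{The conjecture}

We now leave the symmetric setting. Conditions (\ref{phase}) and (\ref{volume}) detect necks which separate $L$. A torus has necks which do not, and this is the source of the counterexample.

\begin{Theorem}\label{false}
There is a K3 surface with a Calabi--Yau structure which contains, for every $\epsilon>0$, embedded graded Lagrangian tori $L$ and $L'$ with the following properties.

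(i) Both have $|\theta|<\epsilon$. Both satisfy (\ref{phase}) and (\ref{volume}) for every splitting of their homology class into two Lagrangian cycles with nonzero periods.

(ii) $L$ is not hamiltonian isotopic to any special Lagrangian.

(iii) The mean curvature flow of $L'$ becomes singular in finite time.

Moreover, in every dimension $n\ge2$ there is a compact Calabi--Yau manifold containing tori with properties (i) and (iii). In particular Conjecture \ref{conj} is false.
\end{Theorem}

In (i) the pieces may be immersed or singular, so admitting more general connect sums $L_1\#L_2$ does not rescue the conjecture. Part (iii) complements \cite[Theorem 2]{Sz}, and is proved by a different, topological, argument. The tori come from a nodal slide \cite{Sy}. To prove (ii) we study their nearby deformations, in the manner of Chekanov \cite{C1}; compare \cite{BHS}.

\subsection{The surface}

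Start from an elliptic K3 surface with a section and $24$ nodal fibres. Deform it so that the primitive fibre class $F$ stays of type $(1,1)$. Since $H^1(\mathcal O(F))=0$, the pencil deforms too, and its singular fibres stay nodal. By the local Torelli theorem, a very general small deformation $(X,J_1)$ has Picard group $\Z F$. Let $f:X\to\mathbb P^1$ be its fibration, with fibres $F_b$. Every effective divisor in the class $F$ is a fibre.

Choose a Ricci-flat K\"ahler metric, with hyperk\"ahler structure $(J_i,\omega_i)_{i=1}^3$, scaled so that $\int_F\omega_1=1$. Multiply the holomorphic form $\omega_2+i\omega_3$ by a generic unit complex number. Then $\omega_2$ vanishes on an integral class only if $\omega_3$ does too, and so only on $\Z F$. We use the Calabi--Yau structure
$$J=J_2,\qquad\omega=\omega_2,\qquad\Omega=\omega_1-i\omega_3 .$$
Thus \emph{every Lagrangian cycle has its class in $\Z F$, and has $\int\Omega\in\Z$}. A special Lagrangian in the class $F$ is calibrated by $\omega_1$. It is therefore $J_1$-holomorphic, and so is a fibre.

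Let $L$ be a Lagrangian in the class $F$ with $|\theta|<\pi/3$, so that $\Vol(L)<2$. In any splitting, the periods are nonzero integers with sum $1$. One of them is negative, so its phase is an odd multiple of $\pi$. Their absolute values sum to at least $3$. So (\ref{phase}) and (\ref{volume}) both hold.

Near a smooth fibre $F_b$ we use action-angle coordinates $T^2\times O\subset T^*T^2$. Here $O$ is a convex neighbourhood of $0\in H^1(T^2;\R)$, identified with a neighbourhood of $b$. The fibres are the graphs of constant one-forms. The graph of a closed form $\alpha$ is hamiltonian isotopic to the fibre over $[\alpha]$, by linear interpolation.

The next lemma is an instance of the uniqueness theorem of \cite{TY}. The proof that there are no holomorphic discs is that of Solomon and Verbitsky \cite{SoV}.

\begin{Lemma}\label{distinct}
Distinct smooth fibres are not hamiltonian isotopic.
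\end{Lemma}

\begin{Proof}
Otherwise some hamiltonian displaces a fibre $F_b$ from itself. Put $\omega_a=\omega_2\cos a+\omega_3\sin a$, with complex structure $J_a=J_2\cos a+J_3\sin a$. The fibre is Lagrangian for every $\omega_a$. For small $a$, the $\omega_a$-flow of the same hamiltonian still displaces it.

By Chekanov's theorem \cite{C2}, displaceability forces the existence of a nonconstant holomorphic sphere, or disc with boundary on the Lagrangian, for any compatible almost complex structure. On a $J_a$-holomorphic one, the integral of $\omega_2+i\omega_3$ is a positive multiple of $e^{ia}$. But this form takes only countably many values on $H_2(X,F_b;\Z)$. This is a contradiction for generic small $a$.
\end{Proof}

\subsection{The tori}

Let $\tau$ be a holomorphic coordinate on a small neighbourhood $D$ of a critical value $\tau=0$. The set $U=f^{-1}(D)$ retracts onto the nodal fibre, so $\omega=d\lambda$ on $U$ for some one-form $\lambda$.

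Let $V,W$ be a basis of $H_1(F_\tau;\Z)$, with $V$ the vanishing cycle. The monodromy is $W\mapsto W\pm V$, and $W$ generates $H_1(U;\Z)\cong\Z$. Choose a closed one-form $\eta$ on $U$ with $\int_W\eta=1$. Define
$$\mu=\int_V\lambda,\qquad\nu=\int_W\lambda .$$
Then $d\mu=\re(\pi_V\,d\tau)$ and $d\nu=\re(\pi_W\,d\tau)$, where $\pi_V,\pi_W$ are the periods of the holomorphic one-form $(\omega_2+i\omega_3)/d\tau$ on $F_\tau$. At a nodal fibre, $\pi_V$ is holomorphic and nonzero, and $\pi_W=O(\log|\tau|)$. On smooth fibres $\im(\pi_W/\pi_V)\ne0$.

Change coordinate so that $\pi_V\equiv1$, and take $D$ to be a square. Since $V$ shrinks to the node, $\mu=\re\tau$. Choose the sign of $W$ so that $\nu$ increases with $\im\tau$.

Off the ray $\{\mu=0,\ \im\tau\le0\}$ we can choose $W$, and hence $\nu$, to be single valued. The two branches of $\nu$ along the ray differ by $\pm\mu$, which vanishes there. The gradient of $\nu$ is $O(\log|\tau|)$. So $\nu$ extends continuously to $D$. After adding a multiple of $\eta$ to $\lambda$, we have $\nu(0)=0$.

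As $\nu$ is strictly increasing on vertical lines, $(\mu,\nu)$ is a homeomorphism from $D$ onto a neighbourhood of $0\in\R^2$. Call its inverse $\beta$, and put $\Sigma=\{\mu=0,\ \nu\le0\}$. The fact we need is that
\begin{equation}\label{kink}
\beta\text{ is smooth off }\Sigma,\text{ but is not differentiable at any point of }\Sigma\setminus\{0\}.
\end{equation}
Indeed, near such a point, $\mu$ and the continuation of $\nu$ from $\mu>0$ are smooth coordinates on $D$. In them, $\beta(\mu,\nu)=(\mu,\nu\pm\min(\mu,0))$.

Let $\psi_s$ be the local flow of the symplectic vector field dual to $\eta$. It adds $s$ to the period of $\lambda$ on $W$, and preserves the period on $V$. Fix a small $\delta>0$ and let $Q=(-\delta,\delta)^2$. For $\xi\in Q$ and $0\le s\le2\delta$ with $\xi+(0,s)\notin\Sigma$, define
$$L_{\xi,s}=\psi_{-s}\big(F_{\beta(\xi+(0,s))}\big),\qquad L_\xi=L_{\xi,2\delta}.$$
These are embedded Lagrangian tori in the class $F$, on which $\lambda$ has periods $\xi$.

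Near the nodal fibre, $\psi_{-s}$ is $O(\delta)$-close to the identity in $C^1$. So all of these tori are graded, with $|\theta|=O(\delta)$, however large their curvature may be. For small $\delta$ they satisfy Theorem \ref{false}(i). They have two further properties.
\begin{itemize}\itemsep0pt
\item $L_\xi$ is defined, and depends smoothly on $\xi$, on the \emph{whole} square $Q$.
\item For $\xi\notin\Sigma$, the family $L_{\xi,s}$ has zero flux. It is thus a hamiltonian isotopy from $F_{\beta(\xi)}$ to $L_\xi$.
\end{itemize}

To prove (ii), take $\xi\in Q\cap\Sigma$ with $\xi\ne0$. Suppose that a hamiltonian diffeomorphism $\Psi$ carries $L_\xi$ to a special Lagrangian, which must be a smooth fibre. For $\xi'$ near $\xi$, the torus $\Psi(L_{\xi'})$ is the graph over this fibre of a closed one-form depending smoothly on $\xi'$. Hence $L_{\xi'}\approx F_{b(\xi')}$ for a \emph{smooth} map $b$.

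By Lemma \ref{distinct}, $b=\beta$ off $\Sigma$. By continuity, $b=\beta$ on a neighbourhood of $\xi$. This contradicts (\ref{kink}), so $L=L_\xi$ satisfies (ii).

\subsection{Finite time singularities}

Part (iii) does not follow from (ii), because the flow might cease to be embedded, or become singular only at infinite time as in \cite{STW}. We run the same argument again, with the limit of the flow in place of $b$. In the next three lemmas, all flows are smooth flows of \emph{immersed} graded Lagrangian tori in the class $F$, with $|\theta|<\pi/2$, which exist for all $t\ge0$. Weak convergence means convergence of area measures.

\begin{Lemma}\label{weak}
(i) Any sequence of surfaces in the class $F$ with areas tending to $1$ has a subsequence converging weakly to a fibre.

(ii) Along any flow, $\Vol(L_t)\to1$.
\end{Lemma}

\begin{Proof}
(i) A subsequence converges as currents to an integral cycle in the class $F$, of mass at most $1$. This cycle is calibrated by $\omega_1$. So it is a positive holomorphic cycle by King's theorem \cite{K}, and hence a fibre. No mass is lost, so the area measures converge.

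(ii) We use the level set argument of \cite{N1}. By (\ref{heat}) there are times $t_k\to\infty$ at which $\int|\nabla\theta|\to0$. Fix a small $a>0$. By the coarea formula there are regular values $a_k\in(a/2,a)$ for which the length of $\{\theta=a_k\}\subset L_{t_k}$ tends to zero.

Cap off $\{\theta>a_k\}$ with discs of total area $o(1)$, to get cycles $\Gamma_k$. These have bounded area, so they lie in finitely many homology classes. Since $\int_{\Gamma_k}\omega\to0$, eventually $[\Gamma_k]\in\Z F$. Then $\int_{\Gamma_k}\im\Omega=0$, so $\int_{\{\theta>a_k\}}\sin\theta\,\vol\to0$.

Thus the area of $\{\theta>a\}$ tends to zero, and likewise that of $\{\theta<-a\}$. As $\int\cos\theta\,\vol=1$, we get $\lim\Vol(L_t)\le1/\cos a$. Now let $a\to0$.
\end{Proof}

The next lemma is a form of the dynamical stability of special Lagrangians; compare \cite{Li}.

\begin{Lemma}\label{near}
Let $F_b$ be smooth. There is $t_0>0$ with the following property. Suppose that $L^k_t$ are flows with $L^k_0\to F_b$ weakly. Then for large $k$ and all $t\ge t_0$, $L^k_t$ is the graph over $F_b$ of a closed one-form whose class $b_k$ does not depend on $t$. Moreover $b_k\to b$, and $L^k_t\to F_{b_k}$ smoothly as $t\to\infty$.
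\end{Lemma}

\begin{Proof}
Embed $X$ isometrically in Euclidean space. By White's theorem \cite{W}, a smooth flow whose Gaussian density ratios at small scales are close enough to $1$ has interior bounds on its curvature and all derivatives.

The surface $F_b$ has such ratios. On any fixed compact range of small scales, so does $L^k_0$ for large $k$. Huisken's monotonicity formula transfers this to all smaller scales at slightly later times. So for some $t_0$, depending only on $b$, we have uniform bounds on $L^k_t$ for $t\in[t_0,2t_0]$.

Also $\iint|\nabla\theta|^2\le\Vol(L^k_0)-1\to0$. So the area measures at these times still converge to $F_b$. Hence
\begin{equation}\label{smooth}
L^k_t\to F_b\ \text{ smoothly, uniformly for }t\in[t_0,2t_0].
\end{equation}
Thus $L^k_t$ is the graph of a small closed form $\alpha^k_t$ at these times. The flow has zero flux, so $b_k=[\alpha^k_t]$ is constant for as long as the flow remains a graph. Clearly $b_k\to b$.

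Fix a small $\kappa>0$. Suppose that, for infinitely many $k$, the norm $\|\alpha^k_t\|_{C^1}$ reaches $\kappa$ at some first time $t_k>2t_0$. A subsequence of the forms $\alpha^k_{t_k-t_0}$ converges uniformly. By Lemma \ref{weak}(i) the limit is a fibre, and its class is $\lim b_k=b$. Applying (\ref{smooth}) to the flows started at time $t_k-t_0$ gives a contradiction.

So for large $k$ the flow remains a $C^1$-small graph. By Lemma \ref{weak}, the same reasoning identifies every subsequential limit as $t\to\infty$ with $F_{b_k}$. The convergence is smooth by (\ref{smooth}), applied at $b_k$.
\end{Proof}

\begin{Lemma}\label{closed}
Let $L^k_t$ and $L_t$ be flows with $L^k_0\to L_0$ smoothly. Suppose that $L^k_t\to F_{b_k}$ as $t\to\infty$, and that $b_k\to b$ with $F_b$ smooth. Then $L_t\to F_b$ smoothly.
\end{Lemma}

\begin{Proof}
By Lemma \ref{weak}, $L_{t_j}\to F_{b'}$ weakly, for some $t_j\to\infty$ and some $b'$. By Lemma \ref{near} it is enough to show that $b'=b$.

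Suppose not. Choose $0<r<\operatorname{dist}(b,b')$ so that the circle of radius $r$ about $b$ contains no critical value. Let $m$ denote the average of $\operatorname{dist}(f,b)$ over a surface.

By continuous dependence on initial data, there are $k_j\to\infty$ with $L^{k_j}_{t_j}\to F_{b'}$ weakly. For large $j$ we have $m(L^{k_j}_t)>r$ at $t=t_j$, and $m(L^{k_j}_t)<r$ for large $t$. So $m=r$ at some time $t'_j>t_j$.

The areas at the times $t'_j$ tend to $1$, by monotonicity. So a subsequence of the $L^{k_j}_{t'_j}$ converges weakly to a fibre $F_{b''}$ with $\operatorname{dist}(b,b'')=r$. This fibre is smooth. Lemma \ref{near} then gives $b_{k_j}\to b''$, a contradiction.
\end{Proof}

To prove (iii), suppose that the flows of all the tori $L_{\xi,s}$ exist for all time. Assume that one of them converges smoothly to a smooth fibre. Apply Lemma \ref{near} at a fixed late time. It shows that the flows for nearby parameters also converge smoothly to fibres. The limit is given by the class $[\alpha]$ of a graph at a fixed finite time, so it depends smoothly on the parameters. It is locally independent of $s$, because both the family $L_{\xi,s}$ and the flow have zero flux.

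Fix $\xi\notin\Sigma$. Consider the set of $s\in[0,2\delta]$ for which the flow of $L_{\xi,s}$ converges smoothly to $F_{\beta(\xi)}$. It contains $0$. It is open by the previous paragraph, and closed by Lemma \ref{closed}. So $L_\xi$ flows to $F_{\beta(\xi)}$.

By Lemma \ref{closed} again, the same is true for $\xi\in\Sigma\setminus\{0\}$. But then $\beta$ is smooth near such a point, contradicting (\ref{kink}). So some $L'=L_{\xi,s}$ becomes singular in finite time.

\subsection{Higher dimensions}

Let $Y=(\C/a\Z[i])^{n-2}$, with $a^2\notin\mathbb Q\cdot\omega(H_2(X;\Z))$, and let $T\subset Y$ be the real torus. The flow of $L'\times T\subset X\times Y$ is the product flow, so it becomes singular in finite time.

It remains to check (i). Let $A$ be a Lagrangian cycle in $X\times Y$. For $e\in H^{n-2}(Y;\Z)$, let $A_e\in H_2(X;\Z)$ be the projection of $A\cap e$. Then
$$0=\int_A(\omega+\omega_Y)\wedge e\ \in\ \omega(A_e)+a^2\Z .$$
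By the choice of $a$, this forces $\omega(A_e)=0$, and so $A_e\in\Z F$. Hence the period of $A$ lies in $a^{n-2}\Z[i]$, while that of $L'\times T$ is $a^{n-2}$.

If two nonzero Gaussian integers sum to $1$, then one of them has nonpositive real part, and their moduli sum to at least $2$. So (\ref{phase}) and (\ref{volume}) again hold once $|\theta|<\pi/3$. This completes the proof of Theorem \ref{false}. \hfill$\square$

\medskip
We close with two remarks. First, the torus $L$ is not a connect sum of connected embedded graded Lagrangians at all. Any such Lagrangian in $X$ has self-intersection zero, and so is a torus. Entov and Verbitsky \cite{EV} proved that a Maslov-zero Lagrangian torus in a K\"ahler K3 surface has nonzero primitive homology class. Here that class is $\pm F$, and two such classes cannot sum to $F$. So $L$ is vacuously stable with respect to such sums. It therefore also contradicts the existence conjecture of \cite[Conjecture 5.2]{Th} in that form.

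Second, the construction depends on flux, and so on $b_1(L)>0$. The spheres of Theorems \ref{stable} and \ref{JH} behave as predicted, up to the optimal phase bound. We do not know whether Conjecture \ref{conj} holds for all simply connected Lagrangians with $S-I<\pi$.

\end{document}
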